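\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{results}{Main Results}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mt}{\mathcal{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title{Strong Disorder Limits of Multiplicative Cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

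\begin{abstract}
A multiplicative cascade sends an initial measure to zero if that measure is not regular enough. The normalized finite level measures, which are the tree polymer measures, still have subsequential limits in law. We classify these limits for an arbitrary initial measure and any non-lattice weight distribution of mean one. Apart from a Dirac mass that is independent of the weights, a limit is a normalized superposition of stable random measures, whose intensity is itself a cascade of the weights. Conversely, every law of this form is a subsequential limit for a generic initial measure. For Gibbs measures we show that only one stable index appears and we compute it, which gives Poisson--Dirichlet statistics for the atoms and tightness of the centered free energy. We also show that in strong disorder the polymer measures can converge almost surely only to a deterministic Dirac mass. The classification applies to any product of weights with shrinking finite range, including star scale invariant Gaussian multiplicative chaos over an arbitrary reference measure.
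\end{abstract}

\section{Introduction \label{sec:intro}}

Let $\mt$ be the rooted binary tree and let $\Gamma$ be a finite, non-zero measure on its boundary $\partial \mt$. Attach to the vertices independent copies $W(v)$ of a strictly positive random variable $W$ with mean one. For a ray $\xi$ let $X_n(\xi) = W(\xi_1) \cdots W(\xi_n)$ be the product of its first $n$ weights, and set
\begin{align*}
d\Gamma_W^{(n)} = X_n \, d\Gamma, \qquad Z_n = \Gamma_W^{(n)}(\partial \mt), \qquad \mu_n = \Gamma_W^{(n)} / Z_n.
\end{align*}
The measures $\Gamma_W^{(n)}$ converge almost surely to the multiplicative cascade $\Gamma_W$. In the language of statistical mechanics $Z_n$ is a partition function and $\mu_n$ is the tree polymer measure. There are two phases:
\begin{itemize}
\item in \textit{weak disorder} $Z_n$ has a positive limit, and $\mu_n$ converges almost surely to the normalization of $\Gamma_W$,
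\item in \textit{strong disorder} $Z_n \to 0$, and the cascade gives no information about $\mu_n$.
\end{itemize}
A sufficient condition for weak disorder is that $W$ has a moment of order greater than one and $\Gamma$ is $W$-regular \cite{KP76, F02}; we recall the definition in Section \ref{sec:gibbs}. Alberts and Rifkind \cite{AR12} constructed a measure-valued diffusion that couples the cascades at different temperatures for as long as this regularity lasts. Following Waymire and Williams \cite{WW10}, they state two open problems about what happens beyond that point, for a general $\Gamma$: whether $\mu_n$ has a limit, and what the structure of its set of subsequential limits is.

Much is known when $\Gamma$ is the uniform measure, or any measure for which the model is a branching random walk. At the critical temperature $\mu_n$ converges in probability \cite{JW11, AS14}. Below it $\mu_n$ converges in law to a purely atomic measure with Poisson--Dirichlet masses \cite{Web11, BRV12, DW15, Mad17}, a phenomenon known as freezing. These results rest on self-similarity. It gives sharp asymptotics for $Z_n$, and it makes the limit a fixed point of the smoothing transform, to which the theorem of Durrett and Liggett \cite{DL83} applies. For other initial measures the work we know of concerns non-degeneracy \cite{F02, BJ20}, or critical Gaussian chaos over measures of full dimension \cite{Lac23}.

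The purpose of this paper is to treat every $\Gamma$. In this generality there is no fixed point equation and no formula for the size of $Z_n$. Nonetheless the limits are rigid. Call a random measure $M$ a \textit{stable cascade} if its Laplace functional, conditionally on all of the weights, is
\begin{align*}
\E \left[ e^{-\int f \, dM} \, \middle| \, \textrm{weights} \right] = \exp \left \{ - \int_{\partial \mt \times (0,1]} f(\xi)^{\alpha} \, \nu(d\xi, d\alpha) \right \},
\end{align*}
where, for each $k$, the measure $X_k(\xi)^{-\alpha} \nu(d\xi, d\alpha)$ depends only on the weights beyond generation $k$. Thus the part of $\nu$ with index $\alpha$ is a cascade of the weights $W^{\alpha}$. The part with $\alpha = 1$ appears in $M$ as it is, and the rest is the intensity of a Poisson process of atoms.

\begin{results}
Assume that $\log W$ is non-lattice. All limits in law are taken jointly with the weights.
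\begin{itemize}
\item For any $\Gamma$, each subsequential limit in law of $\mu_n$ has the following form. With some probability $p$ it is a Dirac mass at a ray that is independent of the weights, and otherwise it is a normalized stable cascade.
\item The list is exact: for a generic $\Gamma$, in the sense of Baire, every law of this form is a subsequential limit.
\item The sequence $\log Z_n$ is tight around its median if and only if $p = 0$ for every limit. A limit in law is a limit in probability if and only if it is non-atomic or a deterministic Dirac mass.
\end{itemize}
Assume in addition that $W$ has finite moments of all real orders.
\begin{itemize}
\item If $\Gamma$ is a Gibbs measure of a H\"{o}lder potential and is not $W$-regular, then every limit has $p = 0$ and a single, explicit index $\alpha_c$. If $\alpha_c < 1$ its masses are Poisson--Dirichlet with parameter $\alpha_c$.
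\item In strong disorder, for any $\Gamma$, almost surely either all limit points of the sequence $\mu_n$ are Dirac masses or there are infinitely many limit points. For Gibbs measures the second alternative holds.
\end{itemize}
\end{results}

The first two statements settle the structure problem for limits in law. The last one shows that, outside of a degenerate case, there is no almost sure limit. It also confirms the speculation recorded in \cite{JW11} that in strong disorder the polymer measures over the uniform measure have infinitely many limit points. We should also say what we do not prove. The measures $\nu$ of finite mean have an explicit description (Remark \ref{remark:examples}), but we do not parametrize those of infinite mean, which include the critical cascades. For Gibbs measures we identify the index but do not show that $\nu$ is independent of the subsequence.

The main idea is short. Remove $s$ consecutive generations of weights from deep inside the tree. The mass of each atom of the limit is then seen to be an independent product of $s$ copies of $W$ times something else. Since $s$ is arbitrary, the L\'{e}vy measure of the atoms can be run backwards forever under the random walk with steps $\log W$, and the only measures with this property are mixtures of power laws. This last step is a variant of the theorem of Choquet and Deny \cite{CD60}.

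Related ideas have appeared in stationary settings. Invariance under independent motions was used to identify Poisson statistics by Liggett \cite{Lig78}, by Ruzmaikina and Aizenman \cite{RA05}, in whose proof mixtures of exponential intensities also occur, and by Biskup and Louidor \cite{BL16} for the Gaussian free field. Stable cascades with one index are the atomic chaos measures of \cite{DL83, BJRV13}. Mixtures over the index are analogous to the superpositions of Fisher--KPP fronts studied in \cite{HN01, GWZ26}.

The paper is organized as follows. Section \ref{sec:background} introduces a setting that contains the tree, defines stable cascades, and proves the Choquet--Deny lemma. In Section \ref{sec:structure} we classify the limits, and in Section \ref{sec:converse} we show that all of them occur. Section \ref{sec:gibbs} treats Gibbs measures and Section \ref{sec:as} the almost sure behavior. In Section \ref{sec:applications} we apply the classification to Gaussian multiplicative chaos, to the cascade diffusion, and to the smoothing transform.

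\section{Background and Notation \label{sec:background}}

\subsection{Random Weights}

In Sections \ref{sec:background} through \ref{sec:converse} the geometry of the tree plays no role, so we work with Kahane's multiplicative martingales \cite{Kah87} on a compact metric space $S$ without isolated points.

\begin{assumption}\label{assumption:basic}
The weights $\bW = (W_1, W_2, \ldots)$ are independent, continuous, strictly positive random functions on $S$, and
\begin{itemize}
\item each $W_k(\xi)$ has the law of a fixed variable $W$ with $\E W = 1$,
\item $\log W$ is not supported on a set of the form $a + b \mathbb{Z}$,
\item there are $r_k \downarrow 0$ such that the restrictions of $W_k$ to two sets at distance greater than $r_k$ are independent.
\end{itemize}
\end{assumption}

This assumption is in force throughout. The tree is the case $S = \partial \mt$ with distance $2^{-|\xi \wedge \eta|}$, where $|\xi \wedge \eta|$ is the generation of the last common vertex, together with $W_k(\xi) = W(\xi_k)$ and $r_k = 2^{-k}$. In general we write
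\begin{align*}
X_k = W_1 \cdots W_k, \qquad \cW_k = \sigma(W_1, \ldots, W_k), \qquad \cW = \sigma(\bW),
\end{align*}
and $\bW_{>k} = (W_{k+1}, W_{k+2}, \ldots)$. For a finite measure $M$ we let $M(f) = \int f \, dM$, we let $fM$ be the measure with density $f$, and we let $M^* = M/M(S)$. The polymer measures are $\mu_n = (X_n \Gamma)^*$. Measures carry the weak topology and $\bW$ the product of the uniform topologies. Since $S$ is compact the sequence $(\bW, \mu_n)$ is always tight.

We will use the following observation several times.

\begin{lemma}\label{lemma:fraction}
Let $a$ be a non-zero finite measure and $U$ a positive, measurable random function with $\P(U(\xi) \geq t) \geq \eta$ for all $\xi$. Then $\P \left( a(U) \geq t \eta \, a(1)/2 \right) \geq \eta/2$.
\end{lemma}

\begin{proof}
The variable $a^*\{U \geq t\}$ takes values in $[0,1]$ and has mean at least $\eta$. Hence it is at least $\eta/2$ with probability at least $\eta/2$.
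\end{proof}

\subsection{Stable Cascades}

Let $\nu$ be a finite measure on $S \times (0,1]$. For $0 < \alpha < 1$ define $c_{\alpha}$ by $c_{\alpha} \int_0^{\infty} (1 - e^{-x}) x^{-1-\alpha} \, dx = 1$, and let $\{(\xi^i, x_i)\}$ be a Poisson process on $S \times (0,\infty)$ with intensity
\begin{align}\label{eq:intensity}
\int_{\alpha \in (0,1)} \nu(d\xi, d\alpha) \, c_{\alpha} x^{-1-\alpha} \, dx.
\end{align}
We write $\St(\nu)$ for the law of $M = \nu(\cdot \times \{1\}) + \sum_i x_i \delta_{\xi^i}$. For $f \geq 0$ it satisfies
\begin{align}\label{eq:laplace}
\E e^{-M(f)} = \exp \left \{ - \int f(\xi)^{\alpha} \, \nu(d\xi, d\alpha) \right \}.
\end{align}
Taking $f$ constant shows that $M$ is almost surely finite, and almost surely non-zero if $\nu \neq 0$. Taking multiples of indicators shows that the Borel map $\nu \mapsto \St(\nu)$ is injective, so that it has a Borel inverse on its image.

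We call $\nu$ \textit{diffuse} if its marginal on $S$ is non-atomic. In that case $\nu(\cdot \times \{1\})$ is the non-atomic part of $M$, and the Poisson points are exactly the locations and masses of its atoms. There are then either no atoms or infinitely many.

\begin{definition}
A \textit{directing measure} is a random finite measure $\nu$ on $S \times (0,1]$ such that, for every $k \geq 0$, the measure $X_k(\xi)^{-\alpha} \nu(d\xi, d\alpha)$ is almost surely a function of $\bW_{>k}$. The \textit{stable cascade} directed by $\nu$ is the random measure whose conditional law given $\cW$ is $\St(\nu)$.
\end{definition}

By Kolmogorov's $0$-$1$ law a directing measure is either almost surely zero or almost surely non-zero. We will see in Remark \ref{remark:diffuse} that it is automatically diffuse.

\begin{remark}\label{remark:examples}
For any deterministic finite measure $\nu_0$ on $S \times (0,1]$, the positive martingale $X_n^{\alpha} (\E W^{\alpha})^{-n} \nu_0$ converges to a directing measure. Every directing measure $\nu$ of finite mean arises in this way, because this martingale equals $\E[\nu | \cW_n]$ when $\nu_0 = \E \nu$. On the tree the limit is non-zero if $\nu_0$ is the product of the uniform measure with any law on sufficiently small indices \cite{KP76}, so a continuum of indices is possible. The limit of the derivative martingale gives an example with infinite mean.
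\end{remark}

\begin{definition}
Let $\cL$ be the set of laws of pairs $(\bW, \mu)$ obtained as follows. Choose $p \in [0,1]$, a probability measure $\varpi$ on $S$ and, if $p < 1$, a non-zero directing measure $\nu$. Toss a coin that is independent of everything else. With probability $p$ let $\mu = \delta_{\zeta}$, where $\zeta$ has law $\varpi$ and is independent of $\bW$. Otherwise let $\mu = M^*$, where $M$ is the stable cascade directed by $\nu$.
\end{definition}

A random measure is \textit{completely random} if its values on disjoint Borel sets are independent. We use Kingman's description of these measures (\cite{Kin67}, see also \cite[Chapter 3]{Kal17}).

\begin{proposition}[\cite{Kin67}]\label{prop:kingman}
Let $M$ be a finite, completely random measure on $S$, and let $\Pi(d\xi, dx)$ be the expected number of atoms with location in $d\xi$ and mass in $dx$. Then the non-atomic part of $M$ is deterministic and $\int (x \wedge 1) \, d\Pi < \infty$. If $\Pi(\{\xi\} \times (0,\infty)) = 0$ for every $\xi$, then the atoms form a Poisson process with intensity $\Pi$.
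\end{proposition}

\subsection{A Lemma of Choquet--Deny Type}

Let $\cB$ be the cone of Bernstein functions
\begin{align*}
\psi(\lambda) = a + b \lambda + \int_0^{\infty} (1 - e^{-\lambda x}) \, \pi(dx), \qquad \lambda > 0,
\end{align*}
where $a, b \geq 0$ and $\int (x \wedge 1) \, d\pi < \infty$. This cone is closed under finite pointwise limits, and pointwise convergence in it is locally uniform \cite[Chapter 3]{SSV12}. Monotonicity and concavity give
\begin{align}\label{eq:bernstein_bound}
(w \wedge 1) \psi(\lambda) \leq \psi(w \lambda) \leq (w \vee 1) \psi(\lambda),
\end{align}
so the sets $\{ \psi(1) \leq C \}$ are compact. Define $K : \cB \to \cB$ by $K \psi(\lambda) = \E \psi(\lambda W)$. By \eqref{eq:bernstein_bound} the map $K$ is continuous and $K\psi(1) \geq \E[W \wedge 1] \psi(1)$. It follows that each $K^s \cB$ is a closed convex cone.

\begin{lemma}\label{lemma:choquet}
Every $\psi \in \cB_{\infty} := \bigcap_{s \geq 1} K^s \cB$ is of the form $\psi(\lambda) = \int_{[0,1]} \lambda^{\alpha} \, m(d\alpha)$ for a unique finite measure $m$, which depends continuously on $\psi$.
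\end{lemma}

\begin{proof}
Let $\mathcal{O}$ be the set of sequences $\Psi = (\psi_s)_{s \geq 0}$ in $\cB$ with $\psi_0(1) = 1$ and $\psi_s = K \psi_{s+1}$. It is compact, convex and metrizable. By a diagonal argument, each $\psi \in \cB_{\infty}$ with $\psi(1) = 1$ is the first term of such a sequence. For $w > 0$ let
\begin{align*}
T_w \Psi = \bigl( \psi_{s+1}(w \, \cdot)/\psi_1(w) \bigr)_{s \geq 0} \in \mathcal{O}.
\end{align*}
Then $\Psi = \E[\psi_1(W) T_W \Psi]$ and $\E \psi_1(W) = 1$. If $\Psi$ is an extreme point this forces $T_w \Psi = \Psi$ for all $w$ in the support of $W$, and in particular $\psi_1(w\lambda) = \psi_1(w) \psi_0(\lambda)$. Hence the closed multiplicative group
\begin{align*}
\{ t > 0 : \psi_0(t\lambda) = \psi_0(t) \psi_0(\lambda) \textrm{ for all } \lambda \}
\end{align*}
contains all ratios of points of the support. As $\log W$ is non-lattice this group is $(0,\infty)$. Thus $\psi_0(\lambda) = \lambda^{\alpha}$, and $0 \leq \alpha \leq 1$ by \eqref{eq:bernstein_bound}. Choquet's theorem gives the representation. Uniqueness is that of Laplace transforms, and continuity follows from uniqueness and compactness.
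\end{proof}

\section{The Structure of the Limits \label{sec:structure}}

We prove the classification for a class of sequences that is slightly larger than the finite level cascades. The extra generality is used in Section \ref{sec:applications}.

\begin{definition}
A sequence $M_j$ of finite, non-zero random measures is \textit{admissible} if for each $k$ and all large $j$ we can write $M_j = e^{\epsilon_{j,k}} X_k N_{j,k}$, where
\begin{itemize}
\item the random functions $\epsilon_{j,k}$ satisfy $\sup_S |\epsilon_{j,k}| \to 0$ in probability as $j \to \infty$,
\item the pair $(N_{j,k}, \bW_{>k})$ is independent of $\cW_k$,
\item the restrictions of the measure $N_{j,k}$ to two sets at distance greater than $r_k$ are independent.
\end{itemize}
\end{definition}

If $n_j \to \infty$ and the $\Gamma_j$ are any deterministic, finite, non-zero measures, then $X_{n_j} \Gamma_j$ is admissible. Admissibility is preserved by passing to subsequences and by dividing by constants.

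\begin{theorem}\label{theorem:main}
Let $M_j$ be admissible and suppose that $(\bW, M_j^*)$ converges in law to $(\bW, \mu)$. Then the law of $(\bW, \mu)$ belongs to $\cL$. If $p < 1$ then there are constants $c_j$ such that, along a subsequence,
\begin{align}\label{eq:joint}
\bigl( \bW, M_j^*, M_j(S)/c_j \bigr) \to (\bW, \mu, Z)
\end{align}
in law, with $0 < Z \leq \infty$. Moreover $Z = \infty$ exactly when $\mu$ is a Dirac mass, and conditionally on $Z < \infty$ the measure $Z \mu$ is a stable cascade.
\end{theorem}

The proof has three steps. We first record what a limit inherits from the finite level measures, then show that these properties force it to be a stable cascade, and finally find the constants $c_j$.

\subsection{Properties Inherited by the Limit}

\begin{definition}
A finite random measure $M$, defined jointly with the weights, is a \textit{state} if $(M/X_k, \bW_{>k})$ is independent of $\cW_k$ for every $k$.
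\end{definition}

\begin{lemma}\label{lemma:independence}
Let $M_j$ be admissible. Let $\mathbf{f}$ and $\mathbf{g}$ be pairs of bounded, non-negative Borel functions that vanish outside of sets $A$ and $B$, respectively, which are at positive distance. If $(\bW, M_j(\mathbf{f}), M_j(\mathbf{g}))$ converges in law to $(\bW, Y, Y')$, with $Y, Y' \in [0,\infty]^2$, then $Y$ and $Y'$ are conditionally independent given $\cW$.
\end{lemma}

\begin{proof}
Fix $k$ with $r_k < d(A,B)$. Replacing $M_j$ by $X_k N_{j,k}$ does not change the limit. For continuous $\phi, \phi'$ on $[0,\infty]^2$ and a positive continuous function $x$ on $S$, let
\begin{align*}
a_j(x) = \E \phi(N_{j,k}(x \mathbf{f})), \qquad b_j(x) = \E \phi'(N_{j,k}(x \mathbf{g})).
\end{align*}
These functions of $x$ are uniformly bounded and equicontinuous on a separable space, so along a subsequence they converge pointwise to some $a$ and $b$. Testing against bounded continuous functions of $W_1, \ldots, W_k$ gives
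\begin{align*}
\E[\phi(Y) \phi'(Y') | \cW_k] = a(X_k) b(X_k) = \E[\phi(Y) | \cW_k] \, \E[\phi'(Y') | \cW_k].
\end{align*}
Now let $k \to \infty$ and use martingale convergence.
\end{proof}

\begin{proposition}\label{prop:inherit}
Let $M_j$ be admissible, and suppose that $(\bW, M_j^*, M_j(S))$ converges in law to $(\bW, \mu, Z)$, where $Z \in [0,\infty]$ and $\P(Z < \infty) > 0$. Then the event $\{Z < \infty\}$ is independent of $\cW$. Conditionally on this event $M = Z\mu$ is a state, and it is completely random given $\cW$.
\end{proposition}

\begin{proof}
The triple $((\mu/X_k)^*, Z \mu(1/X_k), \bW_{>k})$ is the limit, jointly with $\bW$, of $(N_{j,k}^*, N_{j,k}(S), \bW_{>k})$. It is therefore independent of $\cW_k$. It determines the event $\{Z < \infty\}$ and, on this event, the measure $M/X_k$. This proves the first two claims.

Let $f, g \geq 0$ be continuous with disjoint supports. Choose a continuous $u : S \to [0,1]$ equal to $0$ on the support of $f$ and to $1$ on the support of $g$. Along a subsequence we may assume that $M_j(f)$, $M_j(g)$, and the masses $M_j\{u \leq t\}$ and $M_j\{u \geq t\}$ for rational $t \in (0,1)$, all converge in $[0,\infty]$ jointly with the other variables. Let $F$ and $G$ be the limits of $e^{-M_j(f)}$ and $e^{-M_j(g)}$, and let $A_t$ and $B_t$ be the events that the limits of the two masses are finite. For $t < t'$ and $D = A_t \cap B_{t'}$, Lemma \ref{lemma:independence} gives
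\begin{align}\label{eq:factor}
\E[FG \one_D | \cW] \, \E[\one_D | \cW] = \E[F \one_D | \cW] \, \E[G \one_D | \cW].
\end{align}
The event $D$ contains $\{Z < \infty\} = A_{t'} \cap B_{t'}$, and the difference lies in $A_t \setminus A_{t'}$. Since the events $A_t$ are decreasing, we can choose $t < t'$ so that this difference has arbitrarily small probability. Hence \eqref{eq:factor} also holds with $D = \{Z < \infty\}$.

Thus the conditional Laplace functional of $M$ factors over $f$ and $g$. By separability this holds almost surely for all such pairs at once, so given $\cW$ the restrictions of $M$ to disjoint compact sets are independent. Inner regularity extends this to Borel sets.
\end{proof}

\subsection{Freezing}

The next result is the core of the paper.

\begin{theorem}\label{theorem:freezing}
A state that is completely random given $\cW$ is a stable cascade, and its directing measure is diffuse.
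\end{theorem}

\begin{proof}
Let $M$ be such a state. For a bounded, measurable $F = F(\bW, \xi) \geq 0$ define
\begin{align*}
N_F(\lambda) = \sum_{\xi \in S} F(\bW, \xi) \bigl( 1 - e^{-\lambda M\{\xi\}} \bigr) \leq \lambda \|F\|_{\infty} M(S).
\end{align*}
We first show that
\begin{align}\label{eq:claim}
\E N_F \in \cB_{\infty} \quad \textrm{whenever} \quad \E N_F(1) < \infty.
\end{align}
The total mass $M(S)$ may have infinite mean, so a truncation is needed. Fix $s \geq 1$ and set
\begin{align*}
U_k = W_{k+1} \cdots W_{k+s}, \qquad M_k' = M/U_k, \qquad I_{k,L} = \one \{ M_k'(S) \leq L \}.
\end{align*}
Since $M_k' = X_k \cdot M/X_{k+s}$ and $M$ is a state, $U_k$ is independent of $(W_1, \ldots, W_k, M_k')$. Each $U_k(\xi)$ has the law of a product $U$ of $s$ independent copies of $W$. Suppose for now that $F$ depends on only finitely many of the $W_i$. For large $k$ we may condition on $(W_1, \ldots, W_k, M_k')$ and integrate over $U_k$ one atom at a time. This gives
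\begin{align}\label{eq:remove}
\E[I_{k,L} N_F] = K^s \psi, \quad \textrm{where} \quad \psi(\lambda) = \E \Bigl[ I_{k,L} \sum_{\xi} F(\bW, \xi) \bigl( 1 - e^{-\lambda M_k'\{\xi\}} \bigr) \Bigr].
\end{align}
The function $\psi$ is finite, and so belongs to $\cB$.

Choose a subsequence of $k$ along which, for every integer $L$, the variable $I_{k,L}$ converges to some $J_L$ in the weak-$*$ topology of $L^{\infty}$. By Jensen's inequality
\begin{align*}
\E \bigl( I_{k,L} M(S) - R \bigr)^+ \leq \E (LU - R)^+, \qquad R \geq 0,
\end{align*}
so the variables $I_{k,L} M(S)$ are uniformly integrable in $k$. Truncating $N_F$ at a high level therefore shows that $\E[I_{k,L} N_F] \to \E[J_L N_F]$ pointwise, and likewise $\E[J_L M(S)] \leq L$. As $K^s \cB$ is closed, \eqref{eq:remove} gives
\begin{align}\label{eq:JL}
\E[J_L N_F] \in K^s \cB.
\end{align}
The left side is continuous in $F$ for the $L^1$ norm of the finite measure $\E[J_L M(d\xi); \bW \in d\omega]$. Hence \eqref{eq:JL} holds for all bounded $F \geq 0$.

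If $t$ is a median of $U$, then Lemma \ref{lemma:fraction}, applied conditionally on $M_k'$, gives
\begin{align*}
\P(M_k'(S) > L) \leq 4 \, \P(M(S) > tL/4).
\end{align*}
The bound does not depend on $k$, so $J_L \uparrow 1$ as $L \to \infty$. Monotone convergence in \eqref{eq:JL} shows that $\E N_F \in K^s \cB$ if it is finite. Since $s$ was arbitrary, \eqref{eq:claim} follows.

Now let $\Pi_{\omega}$ be the intensity of the atoms of $M$ given $\bW = \omega$. By Proposition \ref{prop:kingman} the measure $\rho_{\omega}(d\xi) = \int (1 - e^{-x}) \, \Pi_{\omega}(d\xi, dx)$ is finite, so $\rho = \P(d\omega) \rho_{\omega}(d\xi)$ is $\sigma$-finite. Disintegrate $\Pi_{\omega} = \rho_{\omega}(d\xi) \pi_{\omega, \xi}(dx)$ and let
\begin{align*}
\psi_{\omega, \xi}(\lambda) = \int (1 - e^{-\lambda x}) \, \pi_{\omega, \xi}(dx).
\end{align*}
Then $\psi_{\omega,\xi}(1) = 1$ and $\E N_F = \int F \psi_{\omega, \xi} \, d\rho$. By \eqref{eq:claim}, the average of $\psi_{\omega, \xi}$ over any set of finite positive $\rho$-measure lies in the closed convex set $\cB_{\infty}$. The complement of $\cB_{\infty}$ in $C(0,\infty)$ is a countable union of open half-spaces, and so $\psi_{\omega, \xi} \in \cB_{\infty}$ for $\rho$-almost every $(\omega, \xi)$. By Lemma \ref{lemma:choquet},
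\begin{align*}
\psi_{\omega, \xi}(\lambda) = \int \lambda^{\alpha} \, m_{\omega, \xi}(d\alpha)
\end{align*}
for a measurable family of probability measures. They do not charge $0$ or $1$, because $\psi_{\omega,\xi}(0+) = 0$ and $\psi_{\omega,\xi}(\lambda) = o(\lambda)$ at infinity.

In particular $\pi_{\omega, \xi}$ has infinite mass. But $M$ has at most one atom at a given point, so $\Pi_{\omega}(\{\xi\} \times (0,\infty)) \leq 1$. Hence $\rho_{\omega}$ is non-atomic. By Proposition \ref{prop:kingman} the atoms of $M$ are conditionally Poisson, and its non-atomic part $M^{0}$ is a function of the weights. The conditional law of $M$ is therefore $\St(\nu)$, for the diffuse measure
\begin{align*}
\nu(d\xi, d\alpha) = M^0(d\xi) \delta_1(d\alpha) + \rho_{\bW}(d\xi) m_{\bW, \xi}(d\alpha).
\end{align*}
Finally, by \eqref{eq:laplace} the conditional law of $M/X_k$ given $\cW$ is $\St(X_k^{-\alpha} \nu)$. Since $M$ is a state this law is a function of $\bW_{>k}$, and hence so is $X_k^{-\alpha} \nu$.
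\end{proof}

\begin{remark}\label{remark:diffuse}
Reversing the last step shows that every stable cascade is a state, and by \eqref{eq:laplace} it is completely random given $\cW$. Thus Theorem \ref{theorem:freezing} is a characterization, and every directing measure is diffuse.
\end{remark}

\subsection{The Normalizing Constants}

\begin{lemma}\label{lemma:constants}
Let $M_j$ be admissible and let $D_j$ be events such that $(M_j^*, \one_{D_j})$ converges in law to $(\mu, \one_D)$. Suppose that with positive probability $D$ occurs and $\mu$ is not a Dirac mass. Then there are positive constants $c_j$ and $R$ such that
\begin{align*}
\liminf_{j \to \infty} \P \bigl( D_j, \; R^{-1} \leq M_j(S)/c_j \leq R \bigr) > 0.
\end{align*}
\end{lemma}

\begin{proof}
There are $\delta > 0$ and continuous $f, g : S \to [0,1]$ with disjoint supports such that $\P(D, \mu(f) > \delta, \mu(g) > \delta) > 2\delta$. Fix $k$ with $r_k$ smaller than the distance between the supports. For large $j$ the variables $Y_j = N_{j,k}(f)$ and $Y_j' = N_{j,k}(g)$ are independent. If $b$ is large enough then, for large $j$, there is an event $G_j \subset D_j$ of probability at least $\delta$ on which $Y_j$, $Y_j'$ and $M_j(S)$ are within a factor $b$ of each other. For $i \in \mathbb{Z}$ let $p_i = \P(G_j, b^i \leq Y_j < b^{i+1})$. By independence
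\begin{align*}
p_i \leq \P(b^i \leq Y_j < b^{i+1}) \, \P(b^{i-1} \leq Y_j' < b^{i+2}),
\end{align*}
so Cauchy--Schwarz gives $\sum_i \sqrt{p_i} \leq \sqrt{3}$. As $\sum_i p_i \geq \delta$, some $p_i$ is at least $\delta^2/3$. Take $c_j = b^i$ and $R = b^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Whether $\mu$ is a Dirac mass, and if so where it sits, can be read from $(\mu/X_k)^*$. This measure is independent of $\cW_k$, and $k$ is arbitrary, so this information is independent of $\cW$. Let $p$ be the probability that $\mu$ is a Dirac mass. If $p = 1$ we are done.

Suppose that $p < 1$. Lemma \ref{lemma:constants}, with $D_j$ the whole space, gives constants and a subsequence for which \eqref{eq:joint} holds with $Z \in [0,\infty]$ and $\P(0 < Z < \infty) > 0$. By Proposition \ref{prop:inherit} and Theorem \ref{theorem:freezing}, conditionally on $Z < \infty$ the measure $Z\mu$ is a stable cascade. Its directing measure is non-zero with positive probability, hence almost surely. Therefore $Z > 0$ almost surely, and $\mu$ is not a Dirac mass when $Z < \infty$.

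It remains to show that $\mu$ is a Dirac mass when $Z = \infty$. Suppose not. Let $D_j = \{ M_j(S) > L_j c_j \}$, with $L_j \to \infty$ so slowly that $\one_{D_j}$ converges jointly to $\one\{Z = \infty\}$. Lemma \ref{lemma:constants} gives new constants $c_j'$, and necessarily $c_j'/c_j \to \infty$. A subsequential limit $Z'$ of $M_j(S)/c_j'$ satisfies $\P(0 < Z' < \infty) > 0$, so the previous paragraph shows that $Z' > 0$ almost surely. But $\P(Z' = 0) \geq \P(Z < \infty) > 0$, a contradiction.
\end{proof}

\begin{corollary}\label{corollary:modes}
Let $\Gamma$ be any finite, non-zero measure on $S$.
\begin{enumerate}[(i)]
\item The sequence $\log Z_n$ is tight around its median if and only if every subsequential limit of $(\bW, \mu_n)$ has $p = 0$.
\item If $(\bW, \mu_{n_j})$ converges in law to $(\bW, \mu)$, then $\mu_{n_j}$ converges in probability if and only if $\mu$ is almost surely non-atomic or is a deterministic Dirac mass.
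\end{enumerate}
\end{corollary}

\begin{proof}
If $p = 0$ for all limits, then every subsequence has a further one along which $\log Z_n$ converges in law after centering. This gives tightness. Conversely, under tightness we can divide $X_n \Gamma$ by the median of $Z_n$ and apply Proposition \ref{prop:inherit} and Theorem \ref{theorem:freezing} with $0 < Z < \infty$, which gives $p = 0$.

For (ii), joint convergence with $\bW$ is convergence in probability exactly when $\mu$ is a function of $\bW$. This requires $p \in \{0,1\}$. When $p = 1$ it means that $\zeta$ is deterministic. When $p = 0$, no point is an atom of $\mu$ with positive conditional probability given $\cW$, so a $\cW$-measurable $\mu$ is non-atomic. Conversely a non-atomic $\mu$ equals $\nu(\cdot \times \{1\})^*$.
\end{proof}

\section{Every Law in $\cL$ Is a Limit \label{sec:converse}}

In this section we show that Theorem \ref{theorem:main} cannot be improved, even if the initial measure is not allowed to vary along the sequence.

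\begin{theorem}\label{theorem:generic}
There is a residual set of probability measures $\Gamma$ on $S$ for which the set of subsequential limits in law of $(\bW, \mu_n)$ is exactly $\cL$.
\end{theorem}

The non-atomic measures of full support are also residual, so such a $\Gamma$ can be chosen among them. We first realize a single stable cascade. The argument is the usual approximation of extremal Gibbs states by deterministic boundary conditions \cite[Chapter 7]{Geo88}.

\begin{proposition}\label{prop:extreme}
Let $M$ be a stable cascade. Then the law of $(\bW, M)$ is an extreme point of the convex set of laws of states. Moreover there are deterministic finite measures $\Gamma_n$ such that $(\bW, X_n \Gamma_n) \to (\bW, M)$ in law.
\end{proposition}

\begin{proof}
First let $M$ be any state, and let $Q$ be the law of $(\bW, M)$. The $\sigma$-algebras $\mathcal{G}_n = \sigma(M/X_n, \bW_{>n})$ are decreasing. By backward martingale convergence, the conditional law of $(\bW, M)$ given $\mathcal{G}_n$ converges weakly, almost surely, to a random law $Q'$ with $\E Q' = Q$. Under this conditional law $W_1, \ldots, W_n$ keep their distribution, and $M = X_n \Gamma_n$ where $\Gamma_n = M/X_n$ is frozen. Freezing $\bW_{>n}$ has no effect on limits in the product topology. Thus almost every $Q'$ is a limit of laws of $(\bW, X_n \Gamma_n)$ with deterministic $\Gamma_n$. By Proposition \ref{prop:inherit} and Theorem \ref{theorem:freezing} it is the law of a stable cascade, possibly zero. In particular every state is a mixture of stable cascades.

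Both claims now follow if we show that a stable cascade, directed by $\nu$, is not a non-trivial mixture of stable cascades. Given such a mixture, condition on the weights, which have the same law in each component. We obtain a random diffuse measure $\nu'$ with $\E[\St(\nu') | \cW] = \St(\nu)$. The non-atomic part of $M$ shows that $\nu'$ and $\nu$ agree on $S \times \{1\}$. The atoms of $M$ form a Cox process with the intensity \eqref{eq:intensity} of $\nu'$, and also a Poisson process with the intensity of $\nu$. The law of a Cox process determines the law of its intensity \cite[Chapter 3]{Kal17}, so the two intensities agree. Hence $\nu' = \nu$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:generic}]
Fix $Q \in \cL$, an open neighborhood $O$ of $Q$, and an integer $N$. The set of $\Gamma$ for which the law of $(\bW, \mu_n)$ lies in $O$ for some $n \geq N$ is open. We will show that it is dense. Baire's theorem, applied to countably many choices of $O$ and $N$, then shows that for a residual set of $\Gamma$ every law in $\cL$ is a limit. Theorem \ref{theorem:main} gives the opposite inclusion.

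Let $Q$ have parameters $(p, \varpi, \nu)$, with $\nu = 0$ if $p = 1$. Let $M$ and $\Gamma_n$ be as in Proposition \ref{prop:extreme}. Since $\log X_n(\xi)$ is a non-degenerate random walk, its concentration function tends to zero:
\begin{align}\label{eq:spread}
\lim_{n \to \infty} \sup_{x \in \R} \P \bigl( |\log X_n(\xi) - x| \leq R \bigr) = 0 \quad \textrm{for every } R.
\end{align}
We claim that for every $\xi$,
\begin{align}\label{eq:negligible}
\Gamma_n(S) X_n(\xi) \to 0 \quad \textrm{in probability}.
\end{align}
Otherwise \eqref{eq:spread} gives $\eta > 0$ and $L_n \to \infty$ such that $\P(\Gamma_n(S) X_n(\xi) \geq L_n) \geq \eta$ along a subsequence. This probability does not depend on $\xi$, so Lemma \ref{lemma:fraction} contradicts the tightness of $\Gamma_n(X_n)$.

Next we produce the Dirac component. For a large integer $m$ choose distinct points $\zeta_1, \ldots, \zeta_m$, in such a way that their empirical measure tends to $\varpi$ as $m \to \infty$. Let $p_m = p \wedge (1 - 1/m)$ and define $\vartheta$ by $(1 - \vartheta)^m = 1 - p_m$, so that $\vartheta \leq (\log m)/m$. By \eqref{eq:spread} there are $a_n \geq 0$ with $\P(a_n X_n(\xi) > 1) \to \vartheta$. Set
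\begin{align*}
\tilde{\Gamma}_n = \Gamma_n + a_n \sum_{i=1}^m \delta_{\zeta_i}.
\end{align*}
Let $D_n = 0$ if all of the numbers $a_n X_n(\zeta_i)$ are at most one, and otherwise let $D_n$ be the index of the largest. After finitely many steps the walks $\log X_n(\zeta_i)$ move independently. So by \eqref{eq:spread} the logarithms of these numbers drift away from zero and from each other, in probability. It follows that $\P(D_n = 0) \to 1 - p_m$ and $\P(D_n = i) \to p_m/m$ for $i \geq 1$. It also follows that, for fixed $k$, replacing $X_n$ by $X_n/X_k$ leaves $D_n$ unchanged with probability tending to one.

Hence in any subsequential limit $(\bW, M, D)$ of $(\bW, X_n \Gamma_n, D_n)$, the measure $M$ remains a state after conditioning on $D$. By extremality $D$ is independent of $(\bW, M)$. On $\{D_n = 0\}$ the added atoms of $X_n \tilde{\Gamma}_n$ vanish in the limit, while on $\{D_n = i\}$ the atom at $\zeta_i$ tends to infinity and dominates everything else. Therefore the law of $(\bW, (X_n \tilde{\Gamma}_n)^*)$ approaches $Q$ as first $n \to \infty$ and then $m \to \infty$. Moreover the total mass $\tilde{\Gamma}_n(X_n)$ is bounded away from zero in probability, outside of an event whose limiting probability is at most $1/m$.

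Finally let $\Gamma'$ be a finitely supported probability measure; such measures are dense. The probability measure
\begin{align*}
\Gamma = \bigl( \tilde{\Gamma}_n + m \tilde{\Gamma}_n(S) \, \Gamma' \bigr)^*
\end{align*}
is within $1/m$ of $\Gamma'$ in total variation. For each atom $\xi$ of $\Gamma'$,
\begin{align*}
m \tilde{\Gamma}_n(S) X_n(\xi) = m \Gamma_n(S) X_n(\xi) + m^2 a_n X_n(\xi).
\end{align*}
By \eqref{eq:spread} and \eqref{eq:negligible} this tends to zero in probability as $n \to \infty$, outside of an event whose limiting probability is $\vartheta$. So for large $m$, and then large $n$, the law of $(\bW, (X_n \Gamma)^*)$ lies in $O$.
\end{proof}

\section{Gibbs Measures \label{sec:gibbs}}

For the next two sections we return to the tree, and make the moment assumption that is customary for polymers.

\begin{assumption}\label{assumption:tree}
The space is $S = \partial \mt$ with i.i.d. vertex weights, and $\E W^q < \infty$ for all $q \in \R$.
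\end{assumption}

We identify vertices with binary words, write $u_i$ for the ancestor of $u$ in generation $i$, and write $\Gamma(u)$ for the mass of the rays through $u$. We let $X(u)$ be the product of the weights from generation one down to $u$. The letters $c$ and $C$ denote positive constants that depend only on $\Gamma$ and the law of $W$.

A probability measure $\Gamma$ of full support is \textit{quasi-Bernoulli} if
\begin{align}\label{eq:qb}
C^{-1} \Gamma(u) \Gamma(v) \leq \Gamma(uv) \leq C \, \Gamma(u) \Gamma(v)
\end{align}
for all words $u$ and $v$. Its pressure function is $\lambda_{\Gamma}(q) = \lim_n \frac1n \log \sum_{|u|=n} \Gamma(u)^q$. Gibbs measures of H\"{o}lder potentials are quasi-Bernoulli and their pressure is analytic \cite{Rue78}. Define
\begin{align*}
\Lambda(q) = \lambda_{\Gamma}(q) + \log \E W^q, \qquad H(q) = \Lambda(q) - q \Lambda'(q).
\end{align*}
The measure is \textit{$W$-regular} if $\Lambda'(1) < 0$. The function $H$ is strictly decreasing on $[0,1]$, with $H(0) = \log 2$ and $H(1) = -\Lambda'(1)$. So if the pressure is $C^2$ and $\Gamma$ is not $W$-regular, then there is a unique $\alpha_c \in (0,1]$ with $H(\alpha_c) = 0$.

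\begin{theorem}\label{theorem:gibbs}
Under Assumption \ref{assumption:tree}, let $\Gamma$ be a quasi-Bernoulli measure with $C^2$ pressure that is not $W$-regular. Then every subsequential limit of $(\bW, \mu_n)$ has $p = 0$ and a directing measure of the form $\bar{\nu} \otimes \delta_{\alpha_c}$. Consequently $\log Z_n$ is tight around its median, and
\begin{enumerate}[(i)]
\item if $\alpha_c = 1$ then every subsequence of $\mu_n$ has a further subsequence that converges in probability to a non-atomic measure,
\item if $\alpha_c < 1$ then every limit is $\sum_i p_i \delta_{\xi^i}$, where the rays $\xi^i$ are i.i.d. with law $\bar{\nu}^*$ given $\cW$, and $(p_i)$ is an independent Poisson--Dirichlet sequence with parameters $(\alpha_c, 0)$.
\end{enumerate}
\end{theorem}

Because Theorem \ref{theorem:main} has already fixed the form of the limit, the proof needs only rough large deviation estimates. It uses no ballot theorem and no local limit theorem.

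\subsection{Reading the Index from the Weights}

For any initial measure, the indices in the limit can be recovered from the weights that the polymer visits. For a bounded continuous $h$ let $h_{\alpha} = \E[W^{\alpha} h(W)]/\E W^{\alpha}$.

\begin{lemma}\label{lemma:index}
Under Assumption \ref{assumption:tree}, let $(\bW, \mu)$ have its law in $\cL$, and let $\beta \in (0,1]$. Suppose that
\begin{align*}
\lim_{k \to \infty} \frac{1}{k} \sum_{i=1}^k \E \mu(h(W_i)) = h_{\beta}
\end{align*}
for all bounded continuous $h$. Then $p = 0$ and $\nu$ is concentrated on $S \times \{\beta\}$.
\end{lemma}

\begin{proof}
Let $M$ be the stable cascade directed by $\nu \neq 0$, and let $\Psi(\lambda) = \int \lambda^{\alpha} \, d\nu$. Write $1/M(S) = \int_0^{\infty} e^{-\lambda M(S)} \, d\lambda$ and differentiate \eqref{eq:laplace} to get
\begin{align*}
\E[M^*(f) | \cW] = \int f(\xi) g(\alpha) \, d\nu, \qquad g(\alpha) = \int_0^{\infty} \alpha \lambda^{\alpha - 1} e^{-\Psi(\lambda)} \, d\lambda > 0.
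\end{align*}
In particular $\int g \, d\nu = 1$. For $\phi \in C[0,1]$ consider
\begin{align*}
R_k(\phi) = \int \phi(\alpha) \bigl( h(W_k(\xi)) - h_{\alpha} \bigr) \, d\nu.
\end{align*}
The measure $\nu_k = W_k^{-\alpha} \nu$ is independent of $W_k$. Given $\nu_k$, the variable $R_k(\phi)$ is a sum over $|v| = k$ of independent centered terms. Its conditional variance is at most a constant times $\sum_{|v|=k} \nu_k(v)^2$, where $\nu_k(v)$ is the mass of the rays through $v$ with all indices included. On the other hand
\begin{align*}
\sum_{|v|=k} (W(v) \wedge 1)^2 \nu_k(v)^2 \leq \sum_{|v|=k} \nu(v)^2 \to 0,
\end{align*}
since $\nu$ is diffuse. By Lemma \ref{lemma:fraction} the conditional variance tends to zero in probability, and hence so does $R_k(\phi)$.

We also have $|R_k(\phi)| \leq 2 \|h\|_{\infty} \int |\phi| \, d\nu$. Passing to almost surely convergent subsequences and approximating $g$ by polynomials with rational coefficients, we find that $R_k(g) \to 0$ in probability, and it is bounded. Therefore
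\begin{align*}
\lim_{k \to \infty} \E \mu(h(W_k)) = \int h_{\alpha} \, m(d\alpha), \qquad m = p \delta_0 + (1-p) \E[g(\alpha) \nu(S, d\alpha)].
\end{align*}
The hypothesis now says that $\int w^{\alpha - \beta} (\E W^{\beta}/\E W^{\alpha}) \, m(d\alpha) = 1$ on the support of $W$, which has at least three points. The left side is strictly convex in $\log w$ unless $m = \delta_{\beta}$. Since $g > 0$ this proves the lemma.
\end{proof}

\subsection{A Law of Large Numbers Along the Polymer}

For the rest of this section $\Gamma$ is as in Theorem \ref{theorem:gibbs}. Let $V(u) = \log (\Gamma(u) X(u))$. By \eqref{eq:qb} and Fekete's lemma, for $q \in [0,1]$, $|t| \leq 1$ and $i \leq m$,
\begin{align}\label{eq:moments}
c \leq e^{-i\Lambda(q+t) - (m-i)\Lambda(q)} \, \E \sum_{|u|=m} e^{qV(u) + tV(u_i)} \leq C.
\end{align}
We begin with a standard truncated second moment estimate.

\begin{lemma}\label{lemma:count}
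For all large $k$ and each $q \in [0, \alpha_c]$, with probability at least $1 - k^{-2}$,
\begin{align*}
\# \bigl \{ |u| = k : V(u) \geq k \Lambda'(q) - k^{3/4} \bigr \} \geq e^{kH(q) - k^{3/4}}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Delta = k^{3/5}$, $\ell = \lceil k^{2/3} \rceil$ and $m = k - \ell$. Call a vertex $u$ of generation $m$ good if $|V(u_i) - i\Lambda'(q)| \leq \Delta$ for all $i \leq m$, and let $N$ be the number of good vertices. Apply Chernoff's bound to \eqref{eq:moments} with $t = \pm c\Delta/k$. Since $\Lambda$ is $C^2$, the vertices that are not good contribute at most a fraction $Cke^{-c\Delta^2/k}$ of $\E \sum_u e^{qV(u)}$. Hence $\E N \geq c e^{mH(q) - \Delta}$.

If $u$ and $u'$ are good and split at generation $i$, then $V(u') - V(u_i) \geq (m-i)\Lambda'(q) - 2\Delta$. This condition involves no weights on the path to $u$. By Markov's inequality and \eqref{eq:qb}, the expected number of $u'$ that satisfy it is at most $Ce^{(m-i)H(q) + 2\Delta}$. Since $H(q) \geq 0$ we get $\E N^2 \leq Ck e^{mH(q) + 2\Delta} \E N$, and the Paley--Zygmund inequality gives $\P(N \geq \E N/2) \geq e^{-4\Delta}$.

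Now run this experiment with the weights below each vertex $w$ of generation $\ell$. The $2^{\ell}$ trials are independent, so all of them fail with probability at most $\exp\{-2^{\ell} e^{-4\Delta}\}$. The first successful $w$ is independent of $\cW_{\ell}$. As $\Gamma(w) \geq e^{-C\ell}$ and $\E W^{-1} < \infty$, it has $V(w) \geq -C\ell$ except with probability $e^{-\ell}$. By \eqref{eq:qb} its good descendants give the required count.
\end{proof}

Fix a continuous $h$ with $|h| \leq 1$ and let $A_k = \frac{1}{k} \sum_{i \leq k} h(W_i)$. The point of the next lemma is that it is uniform in $n$.

\begin{lemma}\label{lemma:straight}
For $k/2 \leq k' \leq k \leq n$ we have $\E \mu_n(|A_k - A_{k'}|) \leq C k^{-1/10}$.
\end{lemma}

\begin{proof}
We may take $k$ large. For $|u| = k$ let $Y_u = \sum_{|v| = n-k} \Gamma(v) X(uv)/X(u)$. These variables are i.i.d. and independent of $\cW_k$, and by \eqref{eq:qb}
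\begin{align*}
\mu_n(u) \leq C e^{V(u)} Y_u/\tilde{Z}, \qquad \tilde{Z} = \sum_{|u|=k} e^{V(u)} Y_u.
\end{align*}
We will use nothing else about their law. Multiply them by a common constant so that $\E e^{-\tilde{Z}} = 2k^{-2}$, and let $T(y) = \E[1 - \exp\{-e^y Y_u\}]$. The function $T$ is increasing, bounded by one, and satisfies $T(y+t) \leq e^t T(y)$ for $t \geq 0$. For $q \in [0, \alpha_c]$, Lemma \ref{lemma:count} gives
\begin{align*}
2k^{-2} \leq \E \exp \Bigl \{ - \sum_{|u|=k} T(V(u)) \Bigr \} \leq k^{-2} + \exp \Bigl \{ - e^{kH(q) - 2k^{3/4}} T(k\Lambda'(q)) \Bigr \}.
\end{align*}
Therefore
\begin{align}\label{eq:tail}
T(y) \leq e^{3k^{3/4}} e^{qy - k\Lambda(q)}
\end{align}
at $y = k\Lambda'(q)$. For $y \leq k\Lambda'(0)$ the bound \eqref{eq:tail} holds with $q = 0$, by monotonicity. For $y \geq k\Lambda'(\alpha_c)$ it holds with $q = \alpha_c$, since $H(\alpha_c) = 0$ makes the right side at least one. Rounding $q$ to the grid $G = \{ i\alpha_c/k : 0 \leq i \leq k \}$, we obtain
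\begin{align*}
T(y) \leq C e^{3k^{3/4}} \sum_{q \in G} e^{qy - k\Lambda(q)} \quad \textrm{for all } y \in \R.
\end{align*}

Call $u$ bad if $|A_k - A_{k'}| > k^{-1/10}$ on the rays through $u$. Under the tilt by $e^{qV(u)}$ the weights on the path to $u$ are still i.i.d. Hoeffding's inequality and \eqref{eq:moments} therefore give
\begin{align*}
\E \sum_{u \textrm{ bad}} T(V(u)) \leq C k e^{3k^{3/4} - ck^{4/5}} \leq C k^{-2}.
\end{align*}
If $\tilde{Z}_b$ is the contribution of the bad vertices to $\tilde{Z}$, this implies $\E[1 - e^{-\tilde{Z}_b}] \leq Ck^{-2}$. Hence
\begin{align*}
\E[\tilde{Z}_b/\tilde{Z}] \leq \P(\tilde{Z} \leq 1) + \E[\tilde{Z}_b \wedge 1] \leq Ck^{-2},
\end{align*}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:gibbs}]
Fix $\epsilon > 0$, and let $Z_n'$ be the contribution to $Z_n$ of the vertices with $|A_n - h_{\alpha_c}| > \epsilon$. Since $\alpha_c \leq 1$, subadditivity and Hoeffding's inequality give
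\begin{align*}
\E (Z_n')^{\alpha_c} \leq C e^{n\Lambda(\alpha_c) - c\epsilon^2 n}.
\end{align*}
By Lemma \ref{lemma:count}, $Z_n \geq e^{n\Lambda'(\alpha_c) - n^{3/4}}$ with probability tending to one. As $\Lambda(\alpha_c) = \alpha_c \Lambda'(\alpha_c)$, it follows that $Z_n'/Z_n \to 0$ in probability. Hence $\E \mu_n(A_n) \to h_{\alpha_c}$.

Summing Lemma \ref{lemma:straight} over the scales $2^i k \wedge n$ gives $\E \mu_n(|A_k - A_n|) \leq Ck^{-1/10}$ for all $n \geq k$. So any subsequential limit satisfies
\begin{align*}
|\E \mu(A_k) - h_{\alpha_c}| \leq Ck^{-1/10},
\end{align*}
and Lemma \ref{lemma:index} applies with $\beta = \alpha_c$. Tightness and (i) follow from Corollary \ref{corollary:modes}. For (ii), the intensity \eqref{eq:intensity} is now a product measure, so the locations are independent marks of the masses. The normalized masses are Poisson--Dirichlet whatever the value of $\bar{\nu}(S)$.
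\end{proof}

\section{Almost Sure Behavior \label{sec:as}}

We now consider the limit points of $\mu_n$ for a fixed realization of the weights. Even when $\mu_n$ converges in probability, as it does at the critical temperature for the uniform measure, it keeps making excursions away from its limit.

\begin{theorem}\label{theorem:as}
Under Assumption \ref{assumption:tree}, let $\Gamma$ be any finite, non-zero measure with $Z_n \to 0$. Then almost surely either all limit points of $\mu_n$ are Dirac masses or there are infinitely many limit points. In particular an almost sure limit can only be a deterministic Dirac mass. If $\Gamma$ is quasi-Bernoulli with $C^2$ pressure then there are almost surely infinitely many limit points.
\end{theorem}

\begin{proof}
Fix a vertex $v$ with $0 < \Gamma(v) < \Gamma(S)$. For $n \geq |v|$ let $Y_n = \Gamma_W^{(n)}(v)$ and $Y_n' = Z_n - Y_n$. As is usual for polymers (see \cite{CSY03}), we measure time by the accumulated overlap. Write
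\begin{align*}
Y_{n+1}/Y_n = \sum_{|w|=n+1} p_w W(w) =: 1 + D_n, \qquad I_n = \sum_w p_w^2 \leq 1,
\end{align*}
where $(p_w)$ is a $\cW_n$-measurable probability vector. Given $\cW_n$, the variable $D_n$ is centered with variance $\sigma^2 I_n$, where $\sigma^2 = \operatorname{Var} W$, and its fourth moment is at most $CI_n^2$. Jensen's inequality bounds the conditional mean of $(1+D_n)^{-2}$ by $\E W^{-2}$. Using $(1+D)^{-1} = 1 - D + D^2/(1+D)$, we get
\begin{align}\label{eq:step}
\E[(1+D_n)^4 | \cW_n] \leq e^{CI_n}, \qquad \E[(1+D_n)^{-1} | \cW_n] \leq e^{CI_n}.
\end{align}
Define $D_n'$ and $I_n'$ from $Y'$ in the same way; $D_n$ and $D_n'$ are conditionally independent. On the event $\sum I_n < \infty$ both $\sum D_n$ and $\sum D_n^2$ converge, so that $Y_n$ has a positive limit. Hence $\sum I_n = \infty$ almost surely.

Fix $n$, condition on $\cW_n$, and let $\tau$ be the first time at which $\sum_{n \leq i < \tau} (I_i + I_i') \geq 1$. This sum is at most three. By \eqref{eq:step} the martingales $a_i = Y_{i \wedge \tau}/Y_n$ and $b_i = Y'_{i \wedge \tau}/Y'_n$, $i \geq n$, have moments of orders $4$ and $-1$ bounded by $C$. Moreover
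\begin{align*}
\E(a_{\tau} - b_{\tau})^2 = \sigma^2 \, \E \sum_{n \leq i < \tau} (a_i^2 I_i + b_i^2 I_i') \geq \sigma^2 \, \E \inf_i (a_i \wedge b_i)^2 \geq c,
\end{align*}
where the last step is Doob's inequality for $1/a_i$ and $1/b_i$. Thus $a_{\tau} - b_{\tau}$ is centered, its variance is bounded below and its fourth moment is bounded above. It follows that $\P(a_{\tau} - b_{\tau} > c) \geq c$. Together with the moment bounds this gives an $\eta > 0$, independent of $n$, such that the ratio $\rho_n = Y_n/Y_n'$ satisfies
\begin{align*}
\P \bigl( 1 + \eta \leq \rho_i/\rho_n \leq 1/\eta \textrm{ for some } i > n \, \big| \, \cW_n \bigr) \geq \eta.
\end{align*}

By L\'{e}vy's $0$-$1$ law, if $\rho_n$ visits a rational interval $J$ infinitely often then almost surely it also visits $J \cdot [1+\eta, 1/\eta]$ infinitely often. So if $x \in (0,\infty)$ is a limit point of $\rho_n$ then there is another one in $[(1+\eta)x, x/\eta]$, and by iteration there are infinitely many. Note that $\mu_n(v) = \rho_n/(1 + \rho_n)$. A limit point of $\mu_n$ that is not a Dirac mass gives mass in $(0,1)$ to some vertex $v$, and there are countably many vertices. This proves the first claim, and the second follows from Corollary \ref{corollary:modes}.

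In the quasi-Bernoulli case, $Z_n \to 0$ implies that $\Gamma$ is not $W$-regular \cite{F02}, so Theorem \ref{theorem:gibbs} gives $p = 0$. For each $\epsilon > 0$ there is then a $\delta > 0$ such that, for infinitely many $n$, the measure $\mu_n$ is at distance at least $\delta$ from the set of Dirac masses with probability at least $1 - \epsilon$. By Fatou's lemma there is a non-Dirac limit point with probability at least $1 - \epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\section{Applications to Other Models \label{sec:applications}}

\subsection{Gaussian Multiplicative Chaos}

Let $\kappa$ be a smooth, even, positive definite function on $\R^d$, supported in the unit ball, with $\kappa(0) = 1$. Let $G_k$ be independent centered Gaussian fields with covariances $\int_{k-1}^k \kappa(e^s(x-y)) \, ds$. Their sum $G$ is a star scale invariant, log-correlated field. For $\gamma > 0$ the weights $W_k = \exp\{\gamma G_k - \gamma^2/2\}$ satisfy Assumption \ref{assumption:basic} on any closed ball $S$, with $r_k = e^{1-k}$. Theorems \ref{theorem:main} and \ref{theorem:generic} therefore describe the limits of the martingale approximation. The first theorem also covers convolution with a smooth, compactly supported mollifier $\varphi_{\epsilon}$.

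\begin{corollary}
For every $\gamma > 0$ and every finite, non-zero measure $\Gamma$ on $S$, all limits in law of $\bigl( \bW, (e^{\gamma G * \varphi_{\epsilon}} \Gamma)^* \bigr)$ along sequences $\epsilon \to 0$ belong to $\cL$.
\end{corollary}

\begin{proof}
The mollification of $G_1 + \cdots + G_k$ converges uniformly to that field. The mollification of the remaining sum is independent of $\cW_k$, and its range of dependence is less than $r_k$ for small $\epsilon$. So the sequence is admissible.
\end{proof}

For Lebesgue measure and $\gamma^2 > 2d$, the martingale approximation is known to converge, with the single index $\sqrt{2d}/\gamma$ \cite{MRV16}. At $\gamma^2 = 2d$, Lacoin \cite{Lac23} constructs the critical chaos over sufficiently spread out singular measures, and gives examples for which the usual normalization produces zero. The corollary describes what any other normalization can produce in such cases.

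\subsection{The Cascade Diffusion at the End of Its Lifetime}

Attach independent Brownian motions $B_t(v)$ to the vertices of the tree, and let $\Gamma_t$ be the cascade of $\Gamma$ by the weights $\exp\{B_t(v) - t/2\}$. This is the Gaussian diffusion of \cite{AR12}. Suppose that $\Gamma_t \neq 0$ almost surely for each $t < T$, where $0 < T < \infty$. The case of interest is $\Gamma_T = 0$. Let $\bW$ denote the weights at time $T$.

\begin{corollary}
All limits in law of $(\bW, \Gamma_t^*)$ along sequences $t \uparrow T$ belong to $\cL$.
\end{corollary}

\begin{proof}
The weights in the first $k$ generations converge as $t \uparrow T$. After dividing by them, the restrictions of $\Gamma_t$ to the subtrees of generation $k$ are built from disjoint families of deeper Brownian motions. So the sequence is admissible.
\end{proof}

\subsection{The Smoothing Transform Without Stationarity}

Suppose that each vertex $v$, with children $v_L$ and $v_R$, carries the law of a finite variable $Y_v \geq 0$, and that
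\begin{align}\label{eq:smoothing}
Y_v \stackrel{d}{=} W(v_L) Y_{v_L} + W(v_R) Y_{v_R},
\end{align}
with the four variables on the right independent. When $b^{|v|} Y_v$ has the same law for all $v$, for some constant $b$, this is the fixed point equation solved in \cite{DL83}; see \cite{ABM12} for the general stationary theory. We need no relation between the laws other than \eqref{eq:smoothing}.

\begin{corollary}
A family of laws solves \eqref{eq:smoothing} if and only if there is a stable cascade $M$ such that $Y_v$ has the law of $M(v)/X(v)$ for every $v$.
\end{corollary}

\begin{proof}
Given a solution, Kolmogorov's extension theorem constructs the $Y_v$ jointly with the weights so that \eqref{eq:smoothing} holds almost surely, and so that the $Y_v$ of generation $k$ are independent of each other and of $\cW_k$. Then $M(v) = X(v) Y_v$ defines a state. Its masses on disjoint subtrees are independent given $\cW_k$ for all large $k$, and hence given $\cW$. So Theorem \ref{theorem:freezing} applies.

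Conversely, by Proposition \ref{prop:extreme} a stable cascade is a limit in law of measures $X_n \Gamma_n$. For these the variables $(X_n \Gamma_n)(v)/X(v)$ satisfy \eqref{eq:smoothing} whenever $|v| < n$, and the identity passes to the limit.
\end{proof}

\begin{thebibliography}{BJRV13}

\bibitem[ABM12]{ABM12} G.~Alsmeyer, J.~D. Biggins and M.~Meiners. The functional equation of the smoothing transform. \textit{Ann. Probab.} 40, 2012.

\bibitem[AR12]{AR12} T.~Alberts and B.~Rifkind. Diffusions of multiplicative cascades. arXiv:1205.2413, 2012.

\bibitem[AS14]{AS14} E.~A\"{\i}d\'{e}kon and Z.~Shi. The Seneta--Heyde scaling for the branching random walk. \textit{Ann. Probab.} 42, 2014.

\bibitem[BJ20]{BJ20} J.~Barral and X.~Jin. On the action of multiplicative cascades on measures. arXiv:2006.12082, 2020.

\bibitem[BJRV13]{BJRV13} J.~Barral, X.~Jin, R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and KPZ duality. \textit{Comm. Math. Phys.} 323, 2013.

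\bibitem[BL16]{BL16} M.~Biskup and O.~Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \textit{Comm. Math. Phys.} 345, 2016.

\bibitem[BRV12]{BRV12} J.~Barral, R.~Rhodes and V.~Vargas. Limiting laws of supercritical branching random walks. arXiv:1203.5445, 2012.

\bibitem[CD60]{CD60} G.~Choquet and J.~Deny. Sur l'\'{e}quation de convolution $\mu = \mu * \sigma$. \textit{C. R. Acad. Sci. Paris} 250, 1960.

\bibitem[CSY03]{CSY03} F.~Comets, T.~Shiga and N.~Yoshida. Directed polymers in a random environment: path localization and strong disorder. \textit{Bernoulli} 9, 2003.

\bibitem[DL83]{DL83} R.~Durrett and T.~Liggett. Fixed points of the smoothing transformation. \textit{Z. Wahrsch. Verw. Gebiete} 64, 1983.

\bibitem[DW15]{DW15} P.~Dey and E.~Waymire. On normalized multiplicative cascades under strong disorder. arXiv:1503.05152, 2015.

\bibitem[Fan02]{F02} A.~H. Fan. On Markov--Mandelbrot martingales. \textit{J. Math. Pures Appl.} 81, 2002.

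\bibitem[Geo88]{Geo88} H.-O. Georgii. \textit{Gibbs Measures and Phase Transitions}. De Gruyter, 1988.

\bibitem[GWZ26]{GWZ26} H.~Guo, K.~Wang and M.~Zhou. The Hamel--Nadirashvili conjecture for the Fisher--KPP equation. arXiv:2610.27896, 2026.

\bibitem[HN01]{HN01} F.~Hamel and N.~Nadirashvili. Travelling fronts and entire solutions of the Fisher--KPP equation in $\R^N$. \textit{Arch. Ration. Mech. Anal.} 157, 2001.

\bibitem[JW11]{JW11} T.~Johnson and E.~Waymire. Tree polymers in the infinite volume limit at critical strong disorder. \textit{J. Appl. Probab.} 48, 2011.

\bibitem[Kah87]{Kah87} J.-P. Kahane. Positive martingales and random measures. \textit{Chinese Ann. Math. Ser. B} 8, 1987.

\bibitem[Kal17]{Kal17} O.~Kallenberg. \textit{Random Measures, Theory and Applications}. Springer, 2017.

\bibitem[Kin67]{Kin67} J.~F.~C. Kingman. Completely random measures. \textit{Pacific J. Math.} 21, 1967.

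\bibitem[KP76]{KP76} J.-P. Kahane and J.~Peyri\`{e}re. Sur certaines martingales de Beno\^{\i}t Mandelbrot. \textit{Adv. Math.} 22, 1976.

\bibitem[Lac23]{Lac23} H.~Lacoin. Critical Gaussian multiplicative chaos for singular measures. arXiv:2304.05781, 2023.

\bibitem[Lig78]{Lig78} T.~Liggett. Random invariant measures for Markov chains, and independent particle systems. \textit{Z. Wahrsch. Verw. Gebiete} 45, 1978.

\bibitem[Mad17]{Mad17} T.~Madaule. Convergence in law for the branching random walk seen from its tip. \textit{J. Theoret. Probab.} 30, 2017.

\bibitem[MRV16]{MRV16} T.~Madaule, R.~Rhodes and V.~Vargas. Glassy phase and freezing of log-correlated Gaussian potentials. \textit{Ann. Appl. Probab.} 26, 2016.

\bibitem[RA05]{RA05} A.~Ruzmaikina and M.~Aizenman. Characterization of invariant measures at the leading edge for competing particle systems. \textit{Ann. Probab.} 33, 2005.

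\bibitem[Rue78]{Rue78} D.~Ruelle. \textit{Thermodynamic Formalism}. Addison-Wesley, 1978.

\bibitem[SSV12]{SSV12} R.~Schilling, R.~Song and Z.~Vondra\v{c}ek. \textit{Bernstein Functions}, second edition. De Gruyter, 2012.

\bibitem[Web11]{Web11} C.~Webb. Exact asymptotics of the freezing transition of a logarithmically correlated random energy model. \textit{J. Stat. Phys.} 145, 2011.

\bibitem[WW10]{WW10} E.~Waymire and S.~Williams. T-martingales, size biasing, and tree polymer cascades. In \textit{Recent Developments in Fractals and Related Fields}. Birkh\"{a}user, 2010.

\end{thebibliography}

\end{document}
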